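\documentclass{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dom}{dom}

\title[The Vanishing Viscosity Spectrum of Horocycle Flows]{The Vanishing Viscosity Spectrum of Horocycle Flows and Their Time Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add a diffusion of strength $\nu$ to an arbitrary smooth time change of the horocycle flow of a closed hyperbolic surface. We prove that the eigenvalues of the generator, divided by $\nu^{1/3}$, converge as $\nu\to0$. Up to one explicit factor, the limit depends neither on the time change nor on the diffusion, and it is determined by the Laplace spectrum of the surface. This gives the exact leading terms of the spectral gap and of the dissipation time.
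\end{abstract}

\maketitle

\section{Introduction}

Horocycle flows and their time changes are the basic examples of parabolic dynamics. They are uniquely ergodic \cite{Fur73} and mixing \cite{Mar77}, and their correlations decay polynomially \cite{FU12}. A typical smooth time change is not even measurably isomorphic to the horocycle flow \cite{Rat86,FF03}. In this article we determine how the spectrum of any such flow behaves when a small diffusion is added.

Let $\Sigma=\Gamma\backslash\mathbb H^2$ be a closed connected oriented surface of curvature $-1$, and let $M=\Gamma\backslash PSL_2(\R)$ be its unit tangent bundle, with Haar probability measure $m$. The generator $X$ of the geodesic flow and the generators $U,Y$ of the two horocycle flows satisfy
\begin{equation}\label{eq:comm}
[X,U]=U,\qquad [X,Y]=-Y,\qquad [U,Y]=2X .
\end{equation}
Fix a positive function $\alpha\in C^\infty(M)$ with $\int\alpha\,dm=1$. The time change $V=\alpha^{-1}U$ preserves the measure $\mu=\alpha m$. Fix also any smooth Riemannian metric on $M$, and define its non-negative Laplacian on $L^2(\mu)$ by $\langle\Delta f,f\rangle=\int|df|^2d\mu$. We study the advection--diffusion operator
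\[
P_\nu=V+\nu\Delta\colon H^2(M)\to L^2(\mu),\qquad 0<\nu\le1 .
\]
It has discrete spectrum, and it preserves the space $L^2_0(\mu)$ of functions of mean zero. The problem is to describe its eigenvalues as $\nu\to0$.

For hyperbolic flows the answer is known. Dyatlov and Zworski \cite{DZ15} proved that for an Anosov flow the eigenvalues converge to the Pollicott--Ruelle resonances. Drouot \cite{Dro17} obtained the same conclusion for kinetic Brownian motion, and Tao and Zworski \cite{TZ23} deduced optimal $L^2$ decay estimates for contact Anosov flows. For a mixing flow with polynomial decay of correlations, the general theory gives only one-sided information. Relaxation is faster than for the diffusion alone \cite{CKRZ08}. If the flow mixes at the rate $t^{-p}$ from $H^1$ to $H^{-1}$, then the spectral gap is at least $c\nu^{2/(2+p)}$, by Coti Zelati, Delgadino and Elgindi \cite{CDE20} (see also \cite{FI19}). For the horocycle flow $p\le1$, so this bound is at best $c\nu^{2/3}$, and it gets worse if $\Sigma$ has small eigenvalues. We know of no earlier description of the limiting eigenvalues, even for $\alpha=1$.

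The limit is described by the following hypoelliptic operator on $L^2(m)$ and the following constant:
\[
L=U-Y^2,\qquad \kappa=\int_M|\omega|^2\,d\mu .
\]
Here $\omega$ is the $1$-form with $\omega(Y)=1$ and $\omega(X)=\omega(U)=0$. Eigenvalues are always counted with algebraic multiplicity.

\begin{theorem}\label{thm:spec}
The spectrum of $L$ is discrete, and each half-plane $\Re\zeta\le R$ contains only finitely many eigenvalues. Let $R>0$ not be the real part of an eigenvalue, and let $\zeta_1,\dots,\zeta_N$ be the eigenvalues with $\Re\zeta_j<R$. For small $\nu$ the operator $P_\nu$ has exactly $N$ eigenvalues with $\Re z\le R(\kappa\nu)^{1/3}$, and they can be numbered so that
\[
z_j(\nu)=(\kappa\nu)^{1/3}\bigl(\zeta_j+o(1)\bigr),\qquad\nu\to0 .
\]
In particular, the spectral gap of $P_\nu$ is $(\gamma_\Sigma+o(1))(\kappa\nu)^{1/3}$, where
\[
\gamma_\Sigma=\min\{\Re\zeta\mid\zeta\in\sigma(L),\ \zeta\ne0\}\in(0,\infty).
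\]
\end{theorem}

No bound on $\Im z$ is assumed in this statement. Since $P_\nu$ is not normal, its eigenvalues alone do not control the decay of solutions. This decay is usually measured by the dissipation time
\[
\tau(\nu)=\inf\{t\mid\|e^{-tP_\nu}\|_{L^2_0(\mu)}\le e^{-1}\},
\]
whose asymptotics we obtain as well.

\begin{theorem}\label{thm:semi}
There are unitary maps $W_\nu\colon L^2(m)\to L^2(\mu)$ with $W_\nu1=1$ such that, for every $t>0$,
\[
\bigl\|W_\nu^*\,e^{-t(\kappa\nu)^{-1/3}P_\nu}\,W_\nu-e^{-tL}\bigr\|\to0,\qquad\nu\to0 .
\]
There is a constant $\tau_\Sigma\in(0,\infty)$, depending only on $\Sigma$, with $\tau(\nu)=(\tau_\Sigma+o(1))(\kappa\nu)^{-1/3}$. For every $0<\gamma<\gamma_\Sigma$ there is $C$ such that $\|e^{-tP_\nu}\|_{L^2_0(\mu)}\le Ce^{-\gamma(\kappa\nu)^{1/3}t}$ for all $t\ge0$ and all small $\nu$.
\end{theorem}

Thus the exponent $1/3$ is independent of the mixing rate. Small eigenvalues of $\Sigma$ affect only the constants. To say how, consider the random equation $\ddot q=-\sqrt2\,\dot B_t\,q$, where $B_t$ is a standard Brownian motion, and its moment Lyapunov exponent
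\[
\Lambda(p)=\lim_{t\to\infty}\frac1t\log\sup_{|(q(0),\dot q(0))|=1}\E\,|(q(t),\dot q(t))|^p .
\]

\begin{theorem}\label{thm:limit}
Let $\Sigma$ have genus $g$ and positive Laplace eigenvalues $\lambda_1\le\lambda_2\le\cdots$. The non-zero eigenvalues of $L$ are the following.
\begin{enumerate}[(a)]
\item For each $\lambda_j=s(1-s)$, the numbers $\zeta$ for which
\[
-f''-x^2f'-2sxf=\zeta f
\]
has a solution $f\ne0$ on $\R$ such that $|x|^{-2s}f(1/x)$ extends smoothly to $x=0$.
\item For each $n\ge1$, the numbers $e^{\pm i\pi/3}e_{n,k}$, $k\ge1$. Here $0<e_{n,1}<e_{n,2}<\cdots$ are the eigenvalues of the Friedrichs extension of
\[
H_n=-\xi\partial_\xi^2+\frac{n(n-1)}{\xi}+\xi^2\qquad\text{on }L^2((0,\infty),d\xi/\xi).
\]
Each is counted $m_n$ times, where $m_1=g$ and $m_n=(2n-1)(g-1)$ for $n\ge2$.
\end{enumerate}
If $\lambda_1=s(1-s)$ with $0<s\le\frac12$, then $\gamma_\Sigma=-\Lambda(-2s)$. If $\lambda_1>\frac14$, then $\gamma_\Sigma\ge-\Lambda(-1)$.
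\end{theorem}

A related scaling is known in the theory of linear stochastic equations. Pinsky and Wihstutz \cite{PW88} showed that the Lyapunov exponent of a nilpotent $2\times2$ system with noise of variance $\nu$ is of order $\nu^{1/3}$. Baxendale and Goukasian \cite{BG02} combined their rescaling with averaging to treat perturbed Hamiltonian systems. Our renormalization is their diagonal rescaling, acting on functions on $M$. The operator in Theorem~\ref{thm:limit}(a) is the weighted form of the Frisch--Lloyd operator \cite{FL60}, and its link with the representations of $SL_2(\R)$ is studied in \cite{CTT19}.

The proof has three steps. First we conjugate $P_\nu$ by the geodesic flow, run for a time of order $\frac13|\log\nu|$. The coefficients then oscillate rapidly, and they converge weakly to their means because the geodesic flow is mixing. A subelliptic estimate that uses no derivatives of the coefficients turns this into norm resolvent convergence. Second, we prove a smoothing estimate for $e^{-tP_\nu}$ that holds up to the time $\nu^{-1/3}$. It rules out weakly damped eigenvalues with large imaginary part, which resolvent convergence does not detect. Third, we split $L$ along the eigenspaces of the Casimir operator and use holomorphic families of operators on the summands, as Kolb, Weich and Wolf \cite{KWW22} do for kinetic Brownian motion. Our families come from complex dilation \cite{AC71}.

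Section~\ref{sec:prelim} contains the facts we need about time changes, the operator $L$ and convergence of semigroups. The first two steps are carried out in Section~\ref{sec:renorm} and the third in Section~\ref{sec:limit}.

\section{Preliminaries}\label{sec:prelim}

Constants $C$ may depend on $\Sigma$, on $\alpha$ and on the metric of $M$, but not on $\nu$.

\subsection{Time Changes}

We need a frame in which the commutator with $V$ is triangular, with non-vanishing entries next to the diagonal. The commutator $[X,V]$ is the starting point of \cite{FU12}, and averaging it along the flow to make it positive is a device from \cite{Tie15}.

\begin{lemma}\label{lem:frame}
There are a smooth vector field $\widetilde X$ and real functions $b_1,b_2,c\in C^\infty(M)$ with $b_1,b_2>0$ such that
\[
[V,Y]=b_1\widetilde X+cV,\qquad [V,\widetilde X]=-b_2V .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:comm} we have $[X,V]=\rho V$ with $\rho=1-X\alpha/\alpha$, and $\int\rho\,d\mu=1$. Let $\phi_t$ be the flow of $V$. Multiplication by $\alpha$ identifies the finite invariant measures of $U$ with those of $V$. Hence $\phi_t$ is uniquely ergodic by \cite{Fur73}, and
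\[
b_2=\frac1\ell\int_0^\ell\rho\circ\phi_t\,dt
\]
is positive for a large fixed $\ell$. The function $\psi=-\frac1\ell\int_0^\ell(\ell-t)\,\rho\circ\phi_t\,dt$ satisfies $V\psi=\rho-b_2$. For $\widetilde X=X+\psi V$ this gives $[\widetilde X,V]=b_2V$. Finally, $[V,Y]=2\alpha^{-1}X+\alpha^{-1}(Y\alpha)V$, so we can take $b_1=2/\alpha$ and $c=(Y\alpha-2\psi)/\alpha$.
\end{proof}

\subsection{The Limit Operator}

In this subsection all norms refer to $m$, so that $X,U,Y$ are skew-symmetric. Put $\mathcal D=(1-X^2-U^2-Y^2)^{1/2}$ and $\|f\|_r=\|\mathcal D^rf\|$. The next estimate is proved by Kohn's method (see \cite[Ch.~2]{HN05}).

\begin{lemma}\label{lem:sub}
For $0\le\varepsilon\le1$ let $(Z_1,Z_2,Z_3)=(Y,\varepsilon X,\varepsilon^2U)$. If $f,h_0,\dots,h_3\in C^\infty(M)$ satisfy $Uf=h_0+\sum_{j=1}^3Z_jh_j$, then
\[
\|f\|_{1/4}\le C\mathcal N,\qquad
\mathcal N=\|f\|+\sum_{j=1}^3\|Z_jf\|+\sum_{j=0}^3\|h_j\| ,
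\]
with $C$ independent of $\varepsilon$.
\end{lemma}

\begin{proof}
The pseudodifferential operator $G=\mathcal D^{-1}U$ has order $0$. Thus $G$ and $[Z_j,G]$ are bounded on $L^2$, uniformly in $\varepsilon$, and
\[
\|Uf\|_{-1/2}^2=\langle Uf,Gf\rangle=\langle h_0,Gf\rangle-\sum_j\langle h_j,Z_jGf\rangle\le C\mathcal N^2 .
\]
The operator $G'=\mathcal D^{-3/2}X$ has order $-\frac12$, and so do its commutators with $U$ and $Y$. Therefore
\[
\|UG'f\|\le C(\|Uf\|_{-1/2}+\|f\|),\qquad \|YG'f\|_{1/2}\le C(\|Yf\|+\|f\|).
\]
Using $2X=[U,Y]$ we obtain
\[
2\|Xf\|_{-3/4}^2=-\langle Yf,UG'f\rangle+\langle Uf,YG'f\rangle\le C\mathcal N^2 .
\]
So $f$, $Xf$, $Uf$ and $Yf$ are all bounded by $C\mathcal N$ in $H^{-3/4}$. Since $X,U,Y$ is a frame, the lemma follows.
\end{proof}

We give $L$ the domain $\{f\in L^2(m)\mid Lf\in L^2(m)\}$, with derivatives taken in the sense of distributions. Recall that an operator $A$ is m-accretive if and only if $-A$ generates a strongly continuous contraction semigroup.

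\begin{proposition}\label{prop:L}
The operator $L$ is m-accretive, has compact resolvent, and has $C^\infty(M)$ as a core. Its eigenfunctions are smooth. The semigroup $e^{-tL}$ fixes the constants, preserves $L^2_0(m)$, and satisfies $\|e^{-tL}f\|<\|f\|$ for $t>0$ and $0\ne f\in L_0^2(m)$. In particular, $0$ is a simple eigenvalue and all other eigenvalues have positive real part.
\end{proposition}

The proof is given in the appendix.

\subsection{Convergence of Semigroups}

We use the following criterion twice. Let $G_\nu$ be bounded operators on a Hilbert space and let $G$ be compact. Suppose that
\begin{equation}\label{eq:crit}
G_{\nu_n}h_n\to Gh\quad\text{in norm whenever $\nu_n\to0$ and $h_n\rightharpoonup h$ weakly.}
\end{equation}
Then $\|G_\nu-G\|\to0$. Otherwise $\|(G_{\nu_n}-G)h_n\|$ would be bounded below for some $\nu_n\to0$ and unit vectors $h_n$, and a weakly convergent subsequence would contradict \eqref{eq:crit}.

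\begin{proposition}\label{prop:abstract}
Let $A_\nu$ and $A$ be m-accretive operators with compact resolvent on a Hilbert space. Assume that $(A_\nu+1)^{-1}\to(A+1)^{-1}$ in norm as $\nu\to0$, and that $\sup_\nu\|A_\nu e^{-tA_\nu}\|<\infty$ for every $t>0$.
\begin{enumerate}[(a)]
\item For $t>0$ the operator $e^{-tA}$ is compact, and $e^{-tA_\nu}\to e^{-tA}$ in norm.
\item Each half-plane $\Re\zeta\le R$ contains finitely many eigenvalues of $A$. If none lies on its boundary, then the eigenvalues of $A_\nu$ in this half-plane converge to those of $A$, with multiplicities.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By the Trotter--Kato theorem, $e^{-tA_\nu}\to e^{-tA}$ strongly, and the same holds for the adjoints. The operators $F_\nu=(A_\nu+1)e^{-tA_\nu}$ are uniformly bounded, so
\[
e^{-tA_\nu}=(A+1)^{-1}F_\nu+o(1)\quad\text{in norm}.
\]
Hence the images of the unit ball under $e^{-tA_\nu}$ lie within $o(1)$ of a fixed compact set. It follows that $e^{-tA}$ is compact. If $h_n\rightharpoonup h$, then the sequence $e^{-tA_{\nu_n}}h_n$ is precompact. It converges weakly to $e^{-tA}h$ because the adjoints converge strongly. This is \eqref{eq:crit}.

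(b) An eigenvalue $\zeta$ of $A_\nu$ satisfies $|\zeta|e^{-\Re\zeta}\le\|A_\nu e^{-A_\nu}\|\le C$. The resolvents converge in norm uniformly on compact subsets of the resolvent set of $A$, and so the Riesz projections converge in norm (see \cite[Ch.~IV \S3]{Kat76}). Thus each eigenvalue of $A$ is a limit of eigenvalues of $A_\nu$ and obeys the same bound. All eigenvalues with $\Re\zeta\le R$ therefore lie in one fixed disc, where the convergence of the resolvents and of the Riesz projections gives the claim.
\end{proof}

\section{Renormalization of the Viscous Flow}\label{sec:renorm}

Throughout this section $T=(\kappa\nu)^{-1/3}$, and $\nu$ is so small that $T\ge1$. We verify the two hypotheses of Proposition~\ref{prop:abstract} for operators unitarily equivalent to $TP_\nu$.

\subsection{Convergence of the Resolvent}

Write $(E_1,E_2,E_3)=(Y,X,U)$, let $\omega_1=\omega,\omega_2,\omega_3$ be the dual coframe, and put $a_{ij}=\kappa^{-1}\alpha\,\langle\omega_i,\omega_j\rangle$. The matrix $(a_{ij})$ is smooth and positive definite, and
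\begin{equation}\label{eq:P}
\alpha P_\nu=U-T^{-3}\sum_{i,j}E_ia_{ij}E_j,\qquad \int a_{11}\,dm=1 .
\end{equation}
Define the unitary operator $R_Tf(x)=f(x\exp(-(\log T)X))$ on $L^2(m)$, and abbreviate $a^T=R_Ta$ for a function $a$. By \eqref{eq:comm},
\[
R_TE_jR_T^{-1}=TZ_j,\qquad (Z_1,Z_2,Z_3)=(Y,T^{-1}X,T^{-2}U).
\]
For $a\in C^\infty(M)$ and $u\in L^2(m)$ we have, as $T\to\infty$,
\begin{equation}\label{eq:coeff}
\|Z_ja^T\|_\infty=T^{-1}\|E_ja\|_\infty\to0,\qquad a^Tu\rightharpoonup\Bigl(\int a\,dm\Bigr)u .
\end{equation}
The second statement is the mixing property of the geodesic flow. From \eqref{eq:P} we get
\begin{equation}\label{eq:conj}
R_T\,\alpha(TP_\nu+1)\,R_T^{-1}=U+\mathcal A_T+\alpha^T,\qquad \mathcal A_T=-\sum_{i,j}Z_ia_{ij}^TZ_j .
\end{equation}
This operator is elliptic and invertible. Let $K_T$ be its inverse on $L^2(m)$, and let $K=(L+1)^{-1}$.

\begin{lemma}\label{lem:K}
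$\|K_T-K\|\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $h$ be smooth and $f=K_Th$. The positive upper and lower bounds for $(a_{ij}^T)$ and $\alpha^T$ do not depend on $T$. Taking the real part of $\langle h,f\rangle$ therefore gives $\|f\|+\sum_j\|Z_jf\|\le C\|h\|$. Moreover,
\[
Uf=(h-\alpha^Tf)+\sum_iZ_i\Bigl(\sum_ja_{ij}^TZ_jf\Bigr).
\]
Lemma~\ref{lem:sub} yields $\|K_Th\|_{1/4}\le C\|h\|$. By density this holds for all $h\in L^2(m)$.

Now let $T_n\to\infty$ and $h_n\rightharpoonup h$. The sequence $f_n=K_{T_n}h_n$ is precompact in $L^2(m)$. Let $f$ be the norm limit of a subsequence. For $\varphi\in C^\infty(M)$ we have
\[
\langle h_n,\varphi\rangle=\bigl\langle f_n,(-U+\mathcal A_{T_n}+\alpha^{T_n})\varphi\bigr\rangle .
\]
By the first part of \eqref{eq:coeff}, $\mathcal A_T\varphi=-a_{11}^TY^2\varphi+O(T^{-1})$ uniformly on $M$. By the second part, $(\mathcal A_T+\alpha^T)\varphi\rightharpoonup-Y^2\varphi+\varphi$. Passing to the limit gives $(L+1)f=h$ in the sense of distributions, so $f=Kh$. Hence $f_n\to Kh$, and criterion \eqref{eq:crit} applies.
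\end{proof}

The weight $\alpha^T$ converges only weakly, so $R_T$ does not identify $L^2(\mu)$ with $L^2(m)$ isometrically, even in the limit. This is corrected in the next statement.

\begin{proposition}\label{prop:res}
There are unitary maps $W_\nu\colon L^2(m)\to L^2(\mu)$ with $W_\nu1=1$ such that
\[
\|W_\nu^*(TP_\nu+1)^{-1}W_\nu-K\|\to0 .
\]
\end{proposition}

\begin{proof}
Let $J_T$ be $R_T^{-1}$, regarded as a map $L^2(m)\to L^2(\mu)$. It is invertible and uniformly bounded, and $J_T^*=R_T\alpha$. Equation \eqref{eq:conj} says that
\[
(TP_\nu+1)^{-1}=J_TK_TJ_T^* .
\]
Choose an orthonormal basis $\varphi_0=1,\varphi_1,\dots$ of $L^2(m)$. The Gram--Schmidt process turns the sequence $(J_T\varphi_j)_{j\ge0}$ into an orthonormal basis of $L^2(\mu)$. Let $W_\nu\varphi_j$ be its $j$-th vector. Then $W_\nu$ is unitary and $W_\nu1=1$. By \eqref{eq:coeff},
\[
\langle J_T\varphi_i,J_T\varphi_j\rangle_{L^2(\mu)}=\int\alpha^T\varphi_i\overline{\varphi_j}\,dm\to\delta_{ij}.
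\]
Hence $\|(W_\nu-J_T)\varphi_j\|\to0$ for each $j$, and $I_\nu=W_\nu^*J_T$ converges strongly to the identity. Since $K$ and $K^*$ are compact, $I_\nu K\to K$ and $KI_\nu^*\to K$ in norm. Together with Lemma~\ref{lem:K} this gives $I_\nu K_TI_\nu^*\to K$ in norm.
\end{proof}

\subsection{A Smoothing Estimate}

We use a quadratic functional with time-dependent weights, of the kind introduced by H\'erau \cite{Her07} and developed in \cite{Vil09}. Lemma~\ref{lem:frame} suggests building it from $Yf$, $\widetilde Xf$ and $Vf$. However, the direct estimate of the error $\nu[\Delta,V]$ then works only for $t\le\nu^{-1/5}$. We replace $Vf$ by $P_\nu f$, which solves the evolution equation exactly.

\begin{proposition}\label{prop:smooth}
For $0<\nu\le1$ and $0<t\le\nu^{-1/3}$ we have
\[
\|P_\nu e^{-tP_\nu}\|_{L^2(\mu)}\le C(\nu t^5)^{-1/2}.
\]
\end{proposition}

\begin{proof}
All norms refer to $\mu$, so that $V$ is skew-symmetric. Write $P=P_\nu$ and $f=e^{-tP}f_0$ with $f_0$ smooth. Note that $\nu t^3\le1$ and $\nu t\le1$. Put $\delta=\nu t\|df\|^2$, so that
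\begin{equation}\label{eq:energy}
t\tfrac d{dt}\|f\|^2=-2\delta .
\end{equation}
Define $u=(u_1,u_2,u_3)$ by
\[
u_1=(\nu t)^{1/2}\,Yf,\qquad u_2=(\nu t^3)^{1/2}\,\widetilde Xf,\qquad u_3=(\nu t^5)^{1/2}\,Pf .
\]
Then $\|u_1\|^2\le C\delta$. For any differential operator $Z$ on $M$ we have $(\partial_t+P)Zf=[P,Z]f$. Lemma~\ref{lem:frame} and the identity $Vf=Pf-\nu\Delta f$ give
\[
t(\partial_t+P)u=\mathcal Mu+(r_1,r_2,0),\qquad
\mathcal M=\begin{pmatrix}1/2&b_1&0\\0&3/2&-b_2\\0&0&5/2\end{pmatrix},
\]
where
\[
r_1=(\nu t^3)^{1/2}\bigl(cVf+\nu[\Delta,Y]f\bigr),\qquad
r_2=(\nu t^5)^{1/2}\,\nu\bigl(b_2\Delta+[\Delta,\widetilde X]\bigr)f .
\]

\emph{The functional.} For a large constant $N$ let
\[
Q(u)=N^{10}\|u_1\|^2-2N^6\Re\langle u_1,u_2\rangle+N^3\|u_2\|^2+2N\Re\langle u_2,u_3\rangle+\|u_3\|^2 ,
\]
and let $Q(\cdot,\cdot)$ be the associated Hermitian form. Its constant coefficient matrix is at least $\frac12$ times the identity if $N$ is large. The terms of $2\Re Q(\mathcal Mu,u)$ that do not contain $u_1$ are bounded above by
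\[
-2N^6(\min b_1)\|u_2\|^2-2N(\min b_2)\|u_3\|^2+3N^3\|u_2\|^2+5\|u_3\|^2+CN^3\|u_2\|\|u_3\| ,
\]
with $C$ independent of $N$. We have $N^3\|u_2\|\|u_3\|\le N^{11/2}\|u_2\|^2+N^{1/2}\|u_3\|^2$. So we can fix $N$ such that the displayed expression is at most $-3\|u_2\|^2-3\|u_3\|^2$. From now on constants may depend on this $N$. Applying Young's inequality to the terms that contain $u_1$, we find
\[
2\Re Q(\mathcal Mu,u)\le-2\|u\|^2+C\delta .
\]
Since $Q$ has constant coefficients, $V$ does not contribute to $\Re Q(Pu,u)$, and $2\Re Q(Pu,u)\ge\nu\|du\|^2$. Thus
\begin{equation}\label{eq:Q}
t\tfrac d{dt}Q(u)\le-\nu t\|du\|^2-2\|u\|^2+C\delta+C\sum_{i,j}|\langle r_i,u_j\rangle| .
\end{equation}

\emph{The error terms.} Let $D$ be a fixed differential operator of order at most two that annihilates constants. One integration by parts gives $|\langle Df,u_j\rangle|\le C\|df\|(\|du\|+\|u\|)$. For $k=3$ and $k=5$ we have $\nu t^{k-2}\le1$, and therefore
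\begin{equation}\label{eq:err}
\begin{split}
(\nu t^k)^{1/2}\,\nu\,|\langle Df,u_j\rangle|
&\le C(\nu t^{k-2})^{1/2}\,\delta^{1/2}\,(\nu t)^{1/2}(\|du\|+\|u\|)\\
&\le C\delta^{1/2}\bigl((\nu t)^{1/2}\|du\|+\|u\|\bigr).
\end{split}
\end{equation}
This covers $r_2$ and the second part of $r_1$. The remaining part is $r=(\nu t^3)^{1/2}cVf$. We have both
\[
r=\frac ct\,u_3-(\nu t^3)^{1/2}\,\nu\,c\,\Delta f
\qquad\text{and}\qquad
\|r\|\le Ct\,\delta^{1/2}.
\]
Fix $t_0$, independent of $\nu$, so large that for $t\ge t_0$ the term $cu_3/t$ contributes at most $\|u\|^2$ to \eqref{eq:Q}. For $t\ge t_0$ we use the first formula for $r$, together with \eqref{eq:err} for $D=c\Delta$. For $t\le t_0$ we use the bound on $\|r\|$. In both cases Young's inequality gives
\[
t\tfrac d{dt}Q(u)\le C_0\delta
\]
with $C_0$ independent of $\nu$ and $t$.

By \eqref{eq:energy}, the quantity $Q(u)+C_0\|f\|^2$ is non-increasing. It tends to $C_0\|f_0\|^2$ as $t\to0$. Hence $\|u_3\|^2\le2C_0\|f_0\|^2$. The estimate extends to $f_0\in L^2(\mu)$ by density, since $P$ is closed.
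\end{proof}

\subsection{Proof of Theorems \ref{thm:spec} and \ref{thm:semi}}

Let $A_\nu=W_\nu^*TP_\nu W_\nu$. By Proposition~\ref{prop:smooth} and contractivity,
\[
\|A_\nu e^{-tA_\nu}\|\le C(1+t^{-5/2}),\qquad t>0 .
\]
With Proposition~\ref{prop:res} this shows that Proposition~\ref{prop:abstract} applies to $A_\nu$ and $A=L$. We obtain the convergence of the eigenvalues and of the semigroups. The operator $L$ does have non-zero eigenvalues, by Theorem~\ref{thm:limit}(b), whose proof below does not use this section. Proposition~\ref{prop:L} then gives $0<\gamma_\Sigma<\infty$. As $0$ is a simple eigenvalue of $L$ and an eigenvalue of $P_\nu$, the statement about the spectral gap follows.

Let $\Phi(t)=\|e^{-tL}\|_{L^2_0(m)}$. Since $W_\nu1=1$, we have
\[
\|e^{-tTP_\nu}\|_{L^2_0(\mu)}\to\Phi(t),\qquad t>0 .
\]
The operator $e^{-tL}$ is compact. Its norm on $L^2_0(m)$ is therefore attained, and $\Phi(t)<1$ by Proposition~\ref{prop:L}. Compactness also shows that its spectral radius on $L^2_0(m)$ is $e^{-\gamma_\Sigma t}$. So $\Phi$ is positive, and submultiplicativity shows that it decreases strictly to $0$. Also $\Phi(t)\to1$ as $t\to0$ by strong continuity. Consequently
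\[
\tau(\nu)/T\to\tau_\Sigma\coloneqq\inf\{t\mid\Phi(t)\le e^{-1}\}\in(0,\infty).
\]
Finally, for $0<\gamma<\gamma_\Sigma$ the spectral radius formula gives $t_1$ with $\Phi(t_1)<e^{-\gamma t_1}$. The same bound holds for $\|e^{-t_1TP_\nu}\|_{L^2_0(\mu)}$ when $\nu$ is small. Iterating it proves the last assertion of Theorem~\ref{thm:semi}. \qed

\section{Spectrum of the Limit Operator}\label{sec:limit}

We now prove Theorem~\ref{thm:limit}. The eigenspaces of the Casimir operator split into irreducible unitary representations of $PSL_2(\R)$, and
\begin{equation}\label{eq:dec}
L^2_0(m)=\bigoplus_{j\ge1}\pi_{\lambda_j}\ \oplus\ \bigoplus_{n\ge1}m_n\,(D_n^+\oplus D_n^-).
\end{equation}
Here $\pi_\lambda$ is the principal or complementary series representation with Laplace eigenvalue $\lambda$, and $D_n^\pm$ are the discrete series representations with extreme weight $\pm2n$. For this decomposition and for the standard models used below, see \cite{GGP69,Bum97}. The projections onto the summands preserve $C^\infty(M)$ and commute with $L$. Since $L$ has compact resolvent, its spectrum is the union of the spectra of its restrictions, and the multiplicities add.

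\subsection{The Discrete Series}

The two representations $D_n^\pm$ are complex conjugate and $L$ is real, so it suffices to treat one of them. It can be realized on $L^2((0,\infty),d\xi/\xi)$ by
\[
Y=i\xi,\qquad X=-\xi\partial_\xi,\qquad U=-i\mathcal B,\qquad
\mathcal B=-\xi\partial_\xi^2+\frac{n(n-1)}\xi .
\]
The smooth vectors are the functions $\xi^n\varphi(\xi)$ with $\varphi$ a Schwartz function. On them $L=\xi^2-i\mathcal B$, and
\[
\beta(f)\coloneqq\langle\mathcal Bf,f\rangle=\int_0^\infty\Bigl(|f'|^2+\frac{n(n-1)}{\xi^2}|f|^2\Bigr)d\xi\ge0 .
\]
Let $\mathcal Q$ be the completion of the smooth vectors for the norm $(\|f\|^2+\|\xi f\|^2+\beta(f))^{1/2}$. Smooth vectors vanish at $0$, so $C_c^\infty(0,\infty)$ is dense in $\mathcal Q$. Thus $\mathcal Q$ is the form domain of $H_n$. The operator $\xi+\mathcal B=i(U-Y)$ generates the rotations and has the simple eigenvalues $2n,2n+2,\dots$. Since $\xi\le1+\xi^2$, the embedding of $\mathcal Q$ in $L^2$ is compact.

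For $-\frac\pi2<\Im w<\frac\pi6$ consider the form
\[
e^{3w/2+i\pi/4}\,\|\xi f\|^2+e^{-3w/2-i\pi/4}\,\beta(f),\qquad f\in\mathcal Q .
\]
Both coefficients have positive real part, so the form is closed and sectorial. The associated operators are a holomorphic family of type (B) with compact resolvent \cite[Ch.~VII \S4]{Kat76}. Multiplying them by $e^{w/2-i\pi/4}$, we obtain a holomorphic family
\[
L(w)=e^{2w}\xi^2-ie^{-w}\mathcal B .
\]
The operator $L(0)$ is closed and accretive, and it agrees with $L$ on the smooth vectors. These form a core for the m-accretive operator $L$, so $L(0)=L$ on this summand. Also
\[
L(-i\pi/6)=e^{-i\pi/3}H_n .
\]

For real $r$, conjugation by $\exp(rX)$ maps $L(w)$ to $L(w-r)$. By the analytic Fredholm alternative, a fixed number $\zeta$ is an eigenvalue of $L(w)$ either for all $w$ or for a discrete set of $w$ \cite[Ch.~VII \S1.3]{Kat76}. A discrete set that is invariant under real translations is empty. Hence $\sigma(L(w))$ does not depend on $w$. Neither do the multiplicities, because the Riesz projections are continuous in $w$. The eigenvalues of $H_n$ are positive, and they are simple by Sturm--Liouville theory. This gives the family (b).

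\subsection{The Principal and Complementary Series}

Let $\lambda=s(1-s)>0$. The smooth vectors of $\pi_\lambda$ can be identified with the smooth even functions $F$ on $\R^2\setminus\{0\}$ that are homogeneous of degree $-2s$. The group acts on row vectors $v=(v_1,v_2)$ from the right, and
\[
U=v_1\partial_{v_2},\qquad Y=v_2\partial_{v_1}.
\]
In terms of $f(x)=F(x,1)$ we have $Y=\partial_x$ and $U=-x^2\partial_x-2sx$. Smoothness of $F$ at $v_2=0$ means that $|x|^{-2s}f(1/x)$ is smooth at $0$. Eigenfunctions of $L$ are smooth vectors, so we obtain the family (a).

It remains to compute the gap. Let $g_t$ be the left invariant diffusion on $SL_2(\R)$ with generator $Y^2-U$ and $g_0=1$. By It\^o's formula, $e^{-tL}=\E\,\pi(g_t)$ in each summand $\pi$ of \eqref{eq:dec}. The vector $vg_t$ solves
\[
dv_1=\sqrt2\,v_2\,dB_t,\qquad dv_2=-v_1\,dt .
\]
This is the equation that defines $\Lambda$, with $q=v_2$.

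Let $S_t^sF(v)=\E\,F(vg_t)$ act on even functions of degree $-2s$, which we regard as functions on the circle. All moments of $\|g_t^{\pm1}\|$ are finite, so $S_t^s$ is bounded on $C^0$ and on $L^2$. The fields $Y$, $[U,Y]$ and $[U,[U,Y]]$ span $\mathfrak{sl}_2(\R)$, so $\partial_t+L$ is hypoelliptic on $(0,\infty)\times(\R^2\setminus\{0\})$ by \cite{Hor67}. Hence $S_t^s$ maps $L^2$ into $C^\infty$ for $t>0$. By the closed graph theorem it is compact on both $C^0$ and $L^2$. The eigenspaces of $S_1^s$ for non-zero eigenvalues are finite-dimensional $L$-invariant spaces of smooth functions. On either space the spectral radius of $S_1^s$ is therefore $e^{-\gamma(s)}$, where $\gamma(s)$ is the least real part of an eigenvalue of $L$ on $\pi_\lambda$ (and $\gamma(s)=\infty$ if there is none).

For $0<s<1$ the operator $S_t^s$ is positive, and its norm on $C^0$ is $\sup_{|v|=1}\E|vg_t|^{-2s}$. Thus
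\[
\gamma(s)=-\Lambda(-2s).
\]
This function is concave by H\"older's inequality. It satisfies $\gamma(s)=\gamma(1-s)$, because $s$ and $1-s$ give the same representation. So it is non-decreasing on $(0,\frac12]$.

The summands $\pi_\lambda$ with $\lambda\ge\frac14$ and the summands $D_n^\pm$ are weakly contained in the regular representation. For such a representation $\pi$, Herz's majorization principle \cite{Her70} states that the norm of the average of $\pi$ over a probability measure is at most the norm of the same average in the quasi-regular representation on $L^2(\R P^1)$. This means that $\|\E\,\pi(g_t)\|\le\|S_t^{1/2}\|_{L^2}$. All eigenvalues of $L$ on these summands therefore have real part at least $\gamma(\frac12)=-\Lambda(-1)$. The last two assertions of Theorem~\ref{thm:limit} now follow from \eqref{eq:dec}. \qed

\begin{remark}
Lemma~\ref{lem:K} is proved by compactness, so our argument gives no rate for the error $o(1)$ in Theorem~\ref{thm:spec}. Compactness of $\Sigma$ is used both there and, through unique ergodicity, in Lemma~\ref{lem:frame}. We make no claim for surfaces with cusps, or for horocycle flows in variable curvature, whose generators are in general not smooth.
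\end{remark}

\appendix
\section{Proof of Proposition \ref{prop:L}}

The operators $\pm U-Y^2-\zeta$ are hypoelliptic for all $\zeta\in\C$ by H\"ormander's theorem \cite{Hor67}, because $U$, $Y$ and $[U,Y]$ span $TM$. In particular, eigenfunctions of $L$ are smooth. For smooth $f$,
\begin{equation}\label{eq:acc}
\Re\langle(\pm U-Y^2)f,f\rangle=\|Yf\|^2 .
\end{equation}
It follows that $\pm U-Y^2+1$ is injective on distributions. We now argue as in \cite[Ch.~5]{HN05}. Injectivity for the minus sign shows that $(L+1)C^\infty(M)$ is dense. So the closure of $L|_{C^\infty}$ is m-accretive. Injectivity for the plus sign shows that this closure is all of $L$.

Apply Lemma~\ref{lem:sub} with $\varepsilon=0$, $h_0=Lf$, $h_1=Yf$ and $h_2=h_3=0$. Together with \eqref{eq:acc} it gives $\|f\|_{1/4}\le C(\|Lf\|+\|f\|)$ on the core, and hence on $\dom L$. Thus the resolvent is compact. Both $L$ and $L^*$ annihilate the constants, so $e^{-tL}$ fixes them and preserves $L^2_0(m)$.

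Identity \eqref{eq:acc} for $L$ extends to $\dom L$. It gives
\[
\|f\|^2-\|e^{-tL}f\|^2=2\int_0^t\|Ye^{-rL}f\|^2\,dr ,
\]
first for $f\in\dom L$ and then for all $f\in L^2(m)$ by density. Suppose that $f\in L^2_0(m)$ and that the left side vanishes for some $t>0$. Then $Ye^{-rL}f=0$ for almost every $r\in(0,t)$. The flow of $Y$ is ergodic, so $e^{-rL}f=0$ for these $r$. Letting $r\to0$ gives $f=0$. \qed

\end{document}
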